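\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Val}{\operatorname{Val}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Limits of minimal model programs]{Limits of minimal model programs and termination of flips for generalized pairs}
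\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an arbitrary minimal model program for an NQC generalized klt pair terminates if and only if the limit of its log canonical b-divisors is a difference of two nef b-divisors. In particular, in every dimension, a sequence of flips with bounded nef thresholds is finite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\Cc$.

Minimal models are now known to exist. What remains open is whether every run of the minimal model program (MMP) comes to an end. We state this for the NQC generalized pairs (g-pairs) of \cite{BZ16,HL22}.

\begin{conjecture}[Termination]\label{conj:term}
Every MMP starting from a projective $\Qq$-factorial NQC g-klt pair terminates.
\end{conjecture}

Birkar \cite{Bir12b} and Birkar--Hu \cite{BH14} connected the existence of minimal models with Zariski-type decompositions of the adjoint divisor. Han and Li \cite{HL22} showed that, for NQC g-pairs, the minimal model conjecture is equivalent to the existence of weak Zariski decompositions, and that it implies termination with scaling of an ample divisor. Existence of minimal models has recently been proved in all dimensions, along with abundance \cite{OAIa,OAIb}.

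Less is known when the extremal rays are chosen freely. Conjecture \ref{conj:term} holds for fourfolds with rational coefficients \cite{OAIc}, for flips starting from a Gorenstein terminal variety of dimension at most six \cite{Ji26}, and for klt pairs with big boundary \cite{Has26}. A weak Zariski decomposition reduces termination to termination in lower dimensions \cite{Bir07,HM20}. This induction does not close, because it leads to pairs that are not pseudo-effective. By Shokurov \cite{Sho04}, termination follows from two conjectures on minimal log discrepancies. Lower semicontinuity is now a theorem \cite{Lan26,Liu26}, while the ACC is open.

We ask for a decomposition of the \emph{limit} of a given MMP, rather than of its starting point. Let
\begin{equation}\label{eq:mmp}
(X_0,B_0+M_0)\dashrightarrow (X_1,B_1+M_1)\dashrightarrow\cdots
\end{equation}
be an MMP, and let $a_i(E)$ be the log discrepancy of a divisor $E$ with respect to the $i$-th pair. The pullbacks of $K_{X_i}+B_i+M_i$ to all higher models form a b-divisor $\bK_i$. These b-divisors decrease, so they have a coefficientwise limit $\bK_\infty$, in which the coefficient $-\infty$ is allowed. A finite MMP is regarded as an eventually constant sequence.

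\begin{theorem}\label{thm:main}
Let \eqref{eq:mmp} be any MMP of projective $\Qq$-factorial NQC g-klt pairs of dimension $n$. The following are equivalent.
\begin{enumerate}
\item The MMP terminates.
\item $\bK_\infty$ has finite coefficients and descends to a birational model.
\item $\bK_\infty$ has finite coefficients, and $\bK_\infty\equiv\bP-\bQ$ for some nef b-divisor classes $\bP$ and $\bQ$.
\item The functions $a_i$ converge uniformly on the set of divisors $E$ with $a_0(E)\le 2n$.
\end{enumerate}
\end{theorem}

The classes $\bP$ and $\bQ$ in (3) need not descend to any model, and no rationality is required of them (Definition \ref{def:nef}). The theorem assumes neither pseudo-effectivity, nor bigness, nor termination in lower dimensions.

Along a sequence of flips the spaces $N^1(X_i)_\Rr$ are identified with one another. We obtain the following termination theorem, in which the divisors $H_i$ may be unrelated to each other and to the contracted rays.

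\begin{theorem}\label{thm:threshold}
There is no infinite sequence of flips of projective $\Qq$-factorial NQC g-klt pairs with either of the following properties.
\begin{enumerate}
\item[(a)] For infinitely many $i$ there are a projective birational morphism $q_i\colon Y_i\to X_i$ and a nef $\Rr$-divisor $H_i$ on $Y_i$ such that $q_i^*(K_{X_i}+B_i+M_i)+H_i$ is nef, and the classes of the $q_{i*}H_i$ are bounded.
\item[(b)] For infinitely many $i$ there is a pseudo-effective $\Rr$-divisor $H_i$ on $X_i$ such that $K_{X_i}+B_i+M_i+H_i$ is nef, and the classes of the $H_i$ tend to $0$.
\end{enumerate}
\end{theorem}

We refer to (a) as having \emph{bounded nef thresholds}. A special case of (b) is the following statement.

\begin{corollary}\label{cor:mm}
For a projective $\Qq$-factorial NQC g-klt pair, every MMP with scaling of an ample divisor terminates. In particular, the pair has a log terminal model or a Mori fibre space.
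\end{corollary}

Corollary \ref{cor:mm} is known, by \cite{OAIa,OAIb} and the reductions in \cite{HL22,LT22,TX24}. The proof given here uses no non-vanishing or abundance theorem and no special termination. It rests on the existence of very free rational curves in the smooth locus of a klt Fano variety \cite{CT26,Xu26}, through the following local result.

\begin{theorem}\label{thm:local}
Let $X$ be a $\Qq$-factorial klt variety of dimension $n$, let $L_1,\dots,L_s$ be Weil divisors on $X$, and let $E$ be an exceptional prime divisor over $X$. For every integer $k\ge1$ there is a $\Zz$-valued divisorial valuation $w$, centered at a closed point of the center of $E$, such that
\[
A_X(w)\le 2n\quad\text{and}\quad w(L_j)\equiv k\ord_E(L_j)\pmod{\Zz}\ \text{ for all } j.
\]
\end{theorem}

Here is an outline of the proof of Theorem \ref{thm:main}. The valuations of bounded log discrepancy form a compact space. The multiplicities of a nef b-divisor class are continuous on this space, so (3) implies (4) by Dini's theorem. Under (4), the small log discrepancies of the $X_i$ accumulate only on a countable set. On the other hand, if their denominators were unbounded, Theorem \ref{thm:local} would produce uncountably many accumulation points. So the denominators are bounded. Each step then raises some small log discrepancy by a definite amount, and by (4) this can happen only finitely often. To prove Theorem \ref{thm:local}, we degenerate holomorphic annuli in the smooth locus of $X$ to a nodal curve and count parameters.

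\begin{remark}
We do not show that condition (3) always holds, so Conjecture \ref{conj:term} remains open. The closest earlier criteria are \cite[Theorem 1.9]{Bir12a} and \cite[Theorem 4.1]{HL22}. They concern an MMP with scaling whose limiting pair has a minimal model.

Several of our tools are borrowed. Moving curves off the singular locus along a relative MMP is the strategy of Chen--Tseng \cite{CT26}. The parameter count combines Mori's method with the finite-dimensional models of arc spaces of Grinberg--Kazhdan and Drinfeld \cite{Dri02} and with the jet computations of \cite{DL99,ELM04}. Orbifold rational curves were used to bound minimal log discrepancies of cones by Li--Zhou \cite{LZ25}. Proposition \ref{prop:siu} adapts Demailly's proof \cite{Dem92} of Siu's semicontinuity theorem.
\end{remark}

Section \ref{sec:prelim} fixes notation and states the results that we quote. Section \ref{sec:discs} deals with deformations of discs in klt varieties. Section \ref{sec:val} contains the proof of Theorem \ref{thm:local} and the compactness and continuity statements. The remaining theorems are proved in Section \ref{sec:proofs}.

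\section{Preliminaries}\label{sec:prelim}

We follow the terminology of \cite{KM98}.

\subsection{Generalized pairs}

By a \emph{divisorial valuation} we mean $v=q\ord_E$, where $E$ is a prime divisor over $X$ and $q\in\Zz_{\ge0}$. The set of these is $\Val$. If $D$ is an $\Rr$-Cartier divisor on a model on which $v$ has a center, then $v(D)$ is $q$ times the coefficient of $E$ in the pullback of $D$. Log discrepancies are extended to $\Val$ by homogeneity, and $A_X$ denotes the log discrepancy of $(X,0)$.

\begin{definition}
A projective \emph{NQC g-pair} $(X,B+M)$ is given by a normal projective variety $X$, an $\Rr$-divisor $B\ge0$, a resolution $f\colon W\to X$, and a divisor $\tilde M=\sum\mu_a\tilde M_a$ on $W$, with $\mu_a>0$ and $\tilde M_a$ nef and Cartier. We put $M=f_*\tilde M$ and require $K_X+B+M$ to be $\Rr$-Cartier. We may replace $W$ by any higher resolution. Write
\[
K_W+B_W+\tilde M=f^*(K_X+B+M).
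\]
The log discrepancy of $v\in\Val$ is $A_W(v)-v(B_W)$. The pair is \emph{g-klt} (resp.\ \emph{g-lc}) if this is positive (resp.\ nonnegative) for all $v\neq0$.
\end{definition}

If $(X,B+M)$ is $\Qq$-factorial and g-klt, then $X$ is klt and the log discrepancies of the pair are at most $A_X$. An \emph{MMP} is a sequence of divisorial contractions and flips of $(K_X+B+M)$-negative extremal rays. Only finitely many of its steps are divisorial. By the negativity lemma, $a_{i+1}(v)\ge a_i(v)$ for all $v$, and the inequality is strict when the center of $v$ on $X_i$ lies in the exceptional locus of the extremal contraction. See \cite[\S4]{BZ16} and \cite[\S3]{HL22}.

We handle real coefficients by uniform rational polytopes. The \emph{rational envelope} of a real vector is the smallest affine subspace defined over $\Qq$ that contains it.

\begin{theorem}[{\cite{HLS19,Che23}}]\label{thm:polytope}
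Fix $n$ and a vector $c=(b_1,\dots,b_k,\mu_1,\dots,\mu_m)$ of positive real numbers. There is a neighborhood $U$ of $c$ in its rational envelope with the following property. Let $(X,\sum b_jD_j+\sum\mu_af_*\tilde M_a)$ be a $\Qq$-factorial g-lc pair of dimension $n$, with $D_j\ge0$ Weil divisors and $\tilde M_a$ nef and Cartier. Then the pair remains g-lc when $c$ is replaced by any point of $U$.
\end{theorem}

\begin{lemma}\label{lem:decomp}
For an MMP \eqref{eq:mmp} there are an integer $N\ge1$ and positive real numbers $r_1,\dots,r_s$, linearly independent over $\Qq$, with the following property. For every $i$ there are Weil divisors $L_{i,j}$ on $X_i$ and functions $a_{i,j}\colon\Val\to\Qq_{\ge0}$ such that
\[
a_i=\sum_{j=1}^s r_ja_{i,j}\quad\text{and}\quad Na_{i,j}(v)+v(L_{i,j})\in\Zz\ \text{ for all }v\in\Val.
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:polytope} to the coefficients of $B_0$ and $\tilde M$. Choose a simplex in $U$ of full dimension, with positive rational vertices, that contains $c$ in its interior. Let $r_j$ be the barycentric coordinates of $c$. They are linearly independent over $\Qq$, by minimality of the rational envelope. The $j$-th vertex defines a g-lc pair $(X_i,B_{i,j}+M_{i,j})$ for each $i$. Let $a_{i,j}$ be its log discrepancy, let $N$ be a common denominator of the vertices, and put $L_{i,j}=N(K_{X_i}+B_{i,j}+M_{i,j})$.
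\end{proof}

\subsection{Nef b-divisor classes}\label{subsec:b}

A divisor is \emph{mobile} if its linear system is nonempty and has no fixed component. The \emph{movable cone} is the closed cone generated by the classes of mobile divisors.

\begin{definition}[cf.\ \cite{BdFF12,DF22}]\label{def:nef}
A \emph{b-divisor class} $\bP$ is a collection of classes $\bP_W\in N^1(W)_\Rr$, one for each smooth projective model $W$, compatible with pushforward. It is \emph{nef} if every $\bP_W$ lies in the movable cone.
\end{definition}

An $\Rr$-Cartier divisor $D$ on a projective model defines a b-divisor $\overline D$ by pullback and pushforward. A b-divisor of this form is said to \emph{descend}. If $D$ is nef, so is the class of $\overline D$. Limits of nef classes, taken on each model, are nef.

Fix a smooth projective model $W$. For a higher smooth model $g\colon W'\to W$, the class $g^*\bP_W-\bP_{W'}$ is represented by a unique exceptional $\Rr$-divisor $N_{W'}$. For $v=q\ord_E$ with $E$ a divisor on $W'$, put
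\[
\sigma_\bP(v)=v(N_{W'}).
\]
This does not depend on $W'$. If $L'$ is mobile on $W'$ and $\mathfrak a$ is the base ideal of $g_*|L'|$, then the coefficient of $E$ in $g^*g_*L'-L'$ is $\ord_E(\mathfrak a)$. Hence $N_{W'}\ge0$ when $\bP$ is nef.

\subsection{Rational curves on Fano orbifolds}

\begin{theorem}[{\cite[Corollary 6.2]{CT26}; see also \cite{Xu26}}]\label{thm:free}
Let $Y$ be a projective klt variety of positive dimension with $-K_Y$ ample. Then there is a morphism $c\colon\Pp^1\to Y_{\rm reg}$ such that $c^*T_Y$ is ample.
\end{theorem}

\begin{lemma}\label{lem:orbifree}
Let $(F,\Delta)$ be a projective klt pair of positive dimension, with $\Delta=\sum(1-1/m_i)D_i$ and $-(K_F+\Delta)$ ample. Let $F^\circ\subset F$ be an open set whose complement has codimension at least two, on which $F$ and $\sum D_i$ are smooth. Let $\mathcal F\to F^\circ$ be the stack obtained by taking the $m_i$-th root of each $D_i$. Then there is a morphism $c\colon\Pp^1\to\mathcal F$ such that $c^*T_{\mathcal F}$ is ample.
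\end{lemma}

\begin{proof}
Put $R=\bigoplus_{k\ge0}H^0(F,\lfloor-k(K_F+\Delta)\rfloor)$ and $Y=\operatorname{Proj}R[t]$, with $\deg t=1$. This projective cone is klt, and $-K_Y$ is linearly equivalent to twice the ample divisor $(t=0)$; see \cite{Kol04}.

The stabilizers of $\mathcal F$ act faithfully on the fibres of $\omega_{\mathcal F}^{-1}$. Remove from the total space of $\omega_{\mathcal F}^{-1}$ the part of the zero section lying over $\sum D_i$. What remains is a smooth variety $Y^\circ$. It is open in $Y$, with complement of codimension at least two. A general deformation of the curve in Theorem \ref{thm:free} lies in $Y^\circ$ \cite[II.3.7]{Kol96}. We compose it with the smooth morphism $Y^\circ\to\mathcal F$, and use that a quotient of an ample bundle is ample.
\end{proof}

\section{Moving discs off the singular locus}\label{sec:discs}

In this section $X\subset\Cc^n\times\Cc^c$ is an affine $\Qq$-factorial klt variety of dimension $n$. We choose the coordinates $(z,y)$ so that the projection $p\colon X\to\Cc^n$ is finite. Its ramification divisor $R$ is a canonical divisor of $X$. Choose equations $\Phi=(\Phi_1,\dots,\Phi_c)$ vanishing on $X$ such that $\delta=\det(\partial_y\Phi)$ is not identically zero on $X$. Near a point of $X$ where $\delta\ne0$, we have $X=\{\Phi=0\}$ and $p$ is \'etale.

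Outside a closed subset of codimension at least two, $X$ is smooth and $p$ has the form
\begin{equation}\label{eq:normalform}
(u_1,\dots,u_n)\longmapsto(u_1^e,u_2,\dots,u_n)
\end{equation}
in local analytic coordinates. Fix a projective log resolution $\pi\colon W\to X$ such that $\pi(\Exc\pi)$ contains this subset, and put $X^\circ=X\setminus\pi(\Exc\pi)$. Fix also a polynomial $h=\delta h'$ that vanishes on $X\setminus X^\circ$ but not on all of $X$.

All curves and germs below are holomorphic, and are assumed not to lie in $\{h=0\}$.

\begin{definition}
A germ $\gamma\colon(\Cc,0)\to X$ is \emph{removable} if, on some closed disc about $0$, it is a uniform limit of maps into $X^\circ$. A germ in a variety over $X$ is removable if its image in $X$ is.
\end{definition}

\subsection{Patching}

\begin{lemma}\label{lem:patch}
Let $\Omega\subset\Cc$ be a closed disc or annulus, and let $\gamma\colon\Omega\to X$ be a curve. Suppose that $h\circ\gamma$ has $d$ zeros counted with multiplicity, none of them on $\partial\Omega$, and that the germ of $\gamma$ at each zero is removable. Then there are curves $\gamma_\nu\colon\Omega\to X^\circ$, converging uniformly to $\gamma$, such that
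\[
p\circ\gamma_\nu=p\circ\gamma+Q_\nu,
\]
where the $Q_\nu$ are polynomial maps of degree less than $3d$ that tend to $0$.
\end{lemma}

\begin{proof}
Let $D$ be a union of small disjoint closed discs about the zeros. Choose maps $(z_\nu,y_\nu)\colon D\to X^\circ$ converging to $\gamma|_D$, and put $g_\nu=h(z_\nu,y_\nu)$. For large $\nu$ the function $g_\nu$ has $d$ zeros and is bounded away from $0$ on $\partial D$.

Let $Q_\nu$ be the polynomial map of degree less than $3d$ that is congruent to $z_\nu-p\circ\gamma$ modulo $g_\nu^3$. Hermite's interpolation formula gives $Q_\nu\to0$. Write
\[
p\circ\gamma+Q_\nu=z_\nu+g_\nu^3u_\nu\quad\text{on }D.
\]
By the maximum principle, $u_\nu\to0$ uniformly. Taylor's formula gives
\[
\Phi\bigl(z_\nu+g_\nu^3u,\ y_\nu+g_\nu^2\,h'\operatorname{adj}(\partial_y\Phi)\,\zeta\bigr)
=g_\nu^3\bigl(\zeta+(\partial_z\Phi)u+g_\nu\Psi_\nu(u,\zeta)\bigr).
\]
Here $h'$ and the derivatives are evaluated at $(z_\nu,y_\nu)$, and $\Psi_\nu$ is a polynomial without constant or linear terms whose coefficients are uniformly bounded holomorphic functions on $D$. By the implicit function theorem, the right side vanishes for $u=u_\nu$ and a holomorphic $\zeta=\zeta_\nu$ tending to $0$.

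This defines a map $\gamma_\nu\colon D\to\{\Phi=0\}$ lifting $p\circ\gamma+Q_\nu$. It lies in $X$ near $\partial D$, hence everywhere. It differs from $(z_\nu,y_\nu)$ by $g_\nu^2$ times a small function. So $h\circ\gamma_\nu$ has the same zeros as $g_\nu$, and $\gamma_\nu=(z_\nu,y_\nu)$ at these zeros. Therefore $\gamma_\nu(D)\subset X^\circ$.

Along the rest of $\gamma$ the map $p$ is \'etale, so there $p\circ\gamma+Q_\nu$ has a unique lift close to $\gamma$. This lift avoids $\{h=0\}$ and agrees with $\gamma_\nu$ near $\partial D$.
\end{proof}

We will use the following consequence twice.
\begin{quote}
$(\star)$ If a germ is a uniform limit, on a closed disc, of curves all of whose germs are removable, then it is removable.
\end{quote}

\subsection{Discs of divisible contact order}

Let $E$ be a component of $\Exc\pi$. A \emph{chart} for $E$ is a smooth variety $V$ with a birational morphism to $X$, on which $E$ appears as a smooth divisor, and such that $V\setminus E$ maps into $X^\circ$.

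\begin{proposition}\label{prop:remove}
For every component $E$ of $\Exc\pi$ there is an integer $m_E\ge1$ with the following property. In any chart for $E$, every germ whose contact order with $E$ is divisible by $m_E$ is removable.
\end{proposition}

\begin{proof}
\emph{Step 1.} It suffices to find $m\ge1$ and a dense Zariski open set $E^\circ\subset E$, in one chart, such that all germs of contact order exactly $m$ at points of $E^\circ$ are removable.

Indeed, any two charts agree near the generic point of $E$. A germ of contact order divisible by $m$ has the form $(u^m,\gamma_2,\dots,\gamma_n)$ in coordinates in which $E$ is the first coordinate hyperplane. Add small general constants to $u,\gamma_2,\dots,\gamma_n$. The new disc meets $E$ only at points of $E^\circ$, each with contact order $m$. So $(\star)$ applies.

\medskip
\emph{Step 2.} Since $X$ is klt, $K_W+\Exc\pi$ is $\Qq$-linearly equivalent over $X$ to an effective divisor with support $\Exc\pi$. A $(K_W+\Exc\pi)$-MMP over $X$ with ample scaling therefore contracts all components of $\Exc\pi$ \cite[Theorem 1.8]{Bir12a}. We use descending induction on the order in which they are contracted.

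Let $V\to V'$ be the step that contracts $E$. Let $E_1,\dots,E_l$ be the other components still present on $V$, and put $m_j=m_{E_j}$. The pair $(V,E+\sum E_j)$ is $\Qq$-factorial and dlt. We use the classification of dlt pairs in codimension two \cite[Chapter 3]{Kol13}. It gives an open set $V^\circ\subset V$, with $E\setminus V^\circ$ of codimension at least two in $E$, on which the following hold:
\begin{itemize}
\item $V^\circ\setminus E$ and $\sum E_j$ are smooth, and the complement of $E+\sum E_j$ maps into $X^\circ$;
\item at a point of $E$, either the pair has simple normal crossings, or no $E_j$ is present and $V^\circ$ is locally the product of a smooth variety and a cyclic quotient surface singularity, with $E$ given by a coordinate axis.
\end{itemize}
Let $\mathcal V\to V^\circ$ be the smooth Deligne--Mumford stack obtained from the canonical stack of $V^\circ$ by taking the $m_j$-th root of each $E_j$. Let $\mathcal E\subset\mathcal V$ be the smooth divisor over $E$.

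Put $\Delta=\operatorname{Diff}_E\bigl(\sum(1-1/m_j)E_j\bigr)$, and let $F$ be a general fibre of $E$ over its image in $V'$. The pair $(F,\Delta|_F)$ is klt with standard coefficients. Each $E_j$ is nef over $V'$, because the contracted curves cover $E$. Hence $-(K_F+\Delta|_F)$ is ample. The part of $\mathcal E$ over $F$ is a root stack as in Lemma \ref{lem:orbifree}, and it has trivial normal bundle in $\mathcal E$.

We obtain a nonconstant morphism $c\colon\Pp^1\to\mathcal E$, contracted in $V'$, such that $c^*T_{\mathcal E}$ is globally generated. Put
\[
m=-\deg c^*\Oo_{\mathcal V}(\mathcal E)>0.
\]
The deformations of $c$ with the same properties pass through every point of a dense open set $E^\circ\subset E$. Shrink $E^\circ$ so that it misses the $E_j$ and the singular locus of $V$.

\medskip
\emph{Step 3.} Let $\gamma$ be a germ of contact order $m$ at a point of $E^\circ$. Let $S$ be the blow-up of $\operatorname{Spec}\Cc[[a,b]]$ at the closed point, $e$ its exceptional curve, and $\ell$ the strict transform of $\{b=0\}$. We regard $\gamma$ as a map on $\ell$, and choose $c\colon e\to\mathcal E$ as above with $c(e\cap\ell)=\gamma(0)$.

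The divisors $\mathcal E$ and $me$ define morphisms from $\mathcal V$ and $S$ to $[\mathbb A^1/\mathbb G_m]$. The first is smooth, with relative tangent bundle $T_{\mathcal V}(-\log\mathcal E)$. So the fibre product $\mathcal T\to S$ is a smooth Deligne--Mumford stack over $S$.

The germ $\gamma$ gives a section of $\mathcal T$ over $\ell$. The curve $c$, together with an isomorphism $c^*\Oo(\mathcal E)\cong\Oo_S(me)|_e$, gives a section over $e$. After rescaling this isomorphism the two sections agree at $e\cap\ell$, so we have a section over $e+\ell$. For $k\ge1$, the obstruction to extending a section from $ke+\ell$ to $(k+1)e+\ell$ lies in
\[
H^1\bigl(\Pp^1,\ c^*T_{\mathcal V}(-\log\mathcal E)\otimes\Oo(k-1)\bigr).
\]
This group vanishes, since $c^*T_{\mathcal V}(-\log\mathcal E)$ is an extension of $c^*T_{\mathcal E}$ by $\Oo$.

By Grothendieck's existence theorem we get a morphism $\varphi\colon S\to V^\circ$ and effective Cartier divisors $D_j$ on $S$ such that
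\begin{equation}\label{eq:phi}
\varphi|_\ell=\gamma,\qquad \varphi^*E=me,\qquad \varphi^*E_j=m_jD_j.
\end{equation}
These data and conditions are of finite presentation over the ring $\Cc\{a,b\}$ of convergent series. By Artin approximation \cite{Art68}, we may take $\varphi$ to be holomorphic near the exceptional curve of the blow-up of $\Cc^2$, still satisfying \eqref{eq:phi}.

Since $X$ is affine, $\varphi$ induces a holomorphic germ $(\Cc^2,0)\to X$. So the discs $a\mapsto\varphi(a,b)$ converge in $X$ to $\gamma$ as $b\to0$. For $b\ne0$ they avoid $E$, and their contact orders with $E_j$ are divisible by $m_j$. By induction all their germs are removable. Hence $\gamma$ is removable by $(\star)$.
\end{proof}

\section{Valuations of bounded log discrepancy}\label{sec:val}

\subsection{Valuations in a prescribed class}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We may assume that $X$ is affine and that the $L_j$ are effective. We use the notation of Section \ref{sec:discs}, with $E$ a component of $\Exc\pi$ and with $h$ vanishing on all the $L_j$.

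Choose a small disc in $W$ that meets $E$ transversally at a general point, and let $\alpha$ be its image in $X$. We may assume that $h\circ\alpha$ vanishes only at $0$. Put $x=\alpha(0)$. Then
\[
\ord_0\alpha^*L_j\equiv\ord_E(L_j)\pmod\Zz.
\]
All curves below lie in a small neighborhood of $x$, in which suitable multiples of $R$ and of the $L_j$ are principal. Their degrees on a curve are therefore given by winding numbers along the boundary, and are constant under small deformations.

\medskip
\emph{Step 1. A family of annuli.} Fix a multiple $N>k$ of $m_E$. For small $\tau\in\Cc$ put
\[
\Gamma_\tau=\{(\xi,\eta)\mid \xi\eta=\tau^N,\ |\xi|\le1,\ |\eta|\le1\}.
\]
This is an annulus for $\tau\ne0$, and a union of two discs meeting in a node for $\tau=0$. For a small fixed $\epsilon>0$ let
\[
\beta_\tau=\epsilon\sum_{j=0}^k\binom Nj\tau^{(N-k)j}\xi^{k-j}
+\epsilon\sum_{j=k+1}^N\binom Nj\tau^{k(N-j)}\eta^{j-k}.
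\]
Then $\beta_0=\epsilon(\xi^k+\eta^{N-k})$, while for $\tau\neq0$ we have $\beta_\tau=\epsilon\,\xi^{k-N}(\xi+\tau^{N-k})^N$ on $\Gamma_\tau$.

Put $\gamma_\tau=\alpha\circ\beta_\tau\colon\Gamma_\tau\to X$. For $\tau\ne0$ the function $h\circ\gamma_\tau$ has a single zero, of multiplicity $d=N\ord_0(h\circ\alpha)$. The germ at this zero has contact order $N$ with $E$. It is removable by Proposition \ref{prop:remove}.

Let $P$ be the space of $\Cc^n$-valued linear combinations of the monomials $\xi^j$ and $\eta^j$ with $0\le j\le J$. Here $J\ge 3d$ is a large integer, to be specified in Step 3. For $(\tau,Q)$ near $0\in\Cc\times P$, the map $p\circ\gamma_\tau+Q$ has a unique lift to $X$ near the two boundary circles that is close to $\gamma_0$. Let $\mathcal A$ be the set of $(\tau,Q)$ for which this lift extends to a curve $\gamma_{\tau,Q}\colon\Gamma_\tau\to X$.

The set $\mathcal A$ is analytic. To see this, expand a coordinate of the lift as $\sum s_j\xi^j$ on one circle and as $\sum t_j\eta^j$ on the other. The coefficients are holomorphic in $(\tau,Q)$. The coordinate extends exactly when
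\[
s_{-j}=\tau^{Nj}t_j\quad\text{and}\quad t_{-j}=\tau^{Nj}s_j\quad\text{for all }j\ge0.
\]
The extension is then $s_0+\sum_{j>0}(s_j\xi^j+t_j\eta^j)$, which is holomorphic in all variables. Let $\rho$ be the degree of $\gamma_{\tau,Q}^*R$, summed over both branches when $\tau=0$. It is constant on $\mathcal A$.

\medskip
\emph{Step 2. A lower bound for the dimension.} Call a point of $\mathcal A$ \emph{good} if its curve lies in $X^\circ$. By Lemma \ref{lem:patch}, each $(\tau,0)$ with $\tau\ne0$ is a limit of good points with the same $\tau$.

Consider a good point with $\tau\ne0$, and let $\gamma$ be its curve. Away from $R$, every small perturbation of $p\circ\gamma$ lifts. At a point where $\gamma$ meets $R$, use \eqref{eq:normalform} and let $\mu$ be the order of $u_1\circ\gamma$. A perturbation lifts there if the Weierstrass polynomial of its first coordinate, which has degree $e\mu$, is an $e$-th power. The $e$-th powers form a submanifold of codimension $(e-1)\mu$ among the monic polynomials of that degree, and $(e-1)\mu$ is the local degree of $\gamma^*R$. So $\mathcal A$ has dimension at least $\dim P+1-\rho$ at this point.

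The germ $(\mathcal A,0)$ has finitely many components. Hence one of them, $\mathcal Z$, has dimension at least $\dim P+1-\rho$ and contains good points arbitrarily near $0$. The points that are not good form an analytic subset, by the proper mapping theorem. So the good points are dense in $\mathcal Z$.

Cut $\mathcal Z$ by the $n+1$ equations $\tau=0$ and $Q(0,0)=0$. We get an analytic germ $\mathcal Z_0\subset P$ at the origin with
\begin{equation}\label{eq:lower}
\operatorname{codim}_P\mathcal Z_0\le\rho+n.
\end{equation}
For $Q\in\mathcal Z_0$ the curve $\gamma_{0,Q}$ sends the node to $x$, because $p$ is finite.

\medskip
\emph{Step 3. An upper bound for the dimension.} Let $W'\to X$ be a log resolution of $h$ and of the maximal ideal of $x$ that is an isomorphism over $\{h\ne0\}$. Let $G_b$ be the components of the preimage of $\{h=0\}$. If the lift to $W'$ of a germ $\gamma$ has contact orders $n_b$ with the $G_b$, put
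\[
A(\gamma)=\sum_b n_bA_X(G_b).
\]
The Jacobian determinant of $W'\to\Cc^n$ vanishes along this lift to order
\[
e=A(\gamma)-\sum_b n_b+\ord\gamma^*R.
\]

Let $\mu\ge2e+\sum n_b$. The $\mu$-jets of $W'$ with contact orders $n_b$ have codimension $\sum n_b$. In local coordinates, add $t^{\mu+1-e}\zeta$ to such a jet, where $\zeta\in(\Cc[t]/t^e)^n$ lies in the kernel of the Jacobian matrix. This changes neither the contact orders nor the image in the space of $\mu$-jets of $\Cc^n$. The kernel has dimension $e$. Hence the images of these jets form a constructible set of codimension at least
\begin{equation}\label{eq:jets}
\sum_b n_b+e=A(\gamma)+\ord\gamma^*R.
\end{equation}

For $Q\in\mathcal Z_0$, let $\gamma'$ and $\gamma''$ be the germs of $\gamma_{0,Q}$ at the node, on the $\xi$-branch and the $\eta$-branch. Let $\gamma^1,\dots,\gamma^l$ be its germs at the other zeros of $h$. The total order of $h$ on these germs is $d$. So only finitely many lists of contact orders occur, and one $\mu$, independent of $J$, works for all of them.

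Take $J\ge(d+1)(\mu+1)$. For any $l\le d$ distinct points other than the node, $P$ then surjects onto the product of the spaces of $\mu$-jets at these points and the space of pairs of $\mu$-jets at the node with a common value. The last space has codimension $n$ among all pairs of jets, and the positions of the $l$ points give $l$ parameters. By \eqref{eq:jets}, the $Q$ with a given list of contact orders lie in a countable union of submanifolds of codimension at least
\[
\rho+A(\gamma')+A(\gamma'')-n+\sum_{a=1}^l\bigl(A(\gamma^a)-1\bigr).
\]
Comparing with \eqref{eq:lower}, we find $Q\in\mathcal Z_0$ such that
\begin{equation}\label{eq:count}
A(\gamma')+A(\gamma'')+\sum_{a=1}^l\bigl(A(\gamma^a)-1\bigr)\le2n.
\end{equation}

\medskip
\emph{Step 4. Conclusion.} Good points are dense in $\mathcal Z$, so each $\gamma^a$ is a limit of discs in the smooth locus of $X$. Weil divisors have integral degree on such discs. Therefore $\ord(\gamma^a)^*R$ and $\ord(\gamma^a)^*L_j$ are integers.

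By \eqref{eq:jets}, each $A(\gamma^a)$ is then an integer, and it is positive since $X$ is klt. So \eqref{eq:count} gives $A(\gamma')\le2n$. Moreover, the degree of $L_j$ on the $\xi$-branch is the same as for $\gamma_0$, namely $k\ord_0\alpha^*L_j$. Hence
\[
\ord(\gamma')^*L_j\equiv k\ord_E(L_j)\pmod\Zz.
\]

Let $w$ be the monomial valuation whose weights are the contact orders of $\gamma'$, along the stratum of $\sum G_b$ that the lift of $\gamma'$ meets. It is $\Zz$-valued and divisorial, with $A_X(w)=A(\gamma')$ and $w(L_j)=\ord(\gamma')^*L_j$. Its center is $x$, because the fibre over $x$ is a union of divisors $G_b$.
\end{proof}

\subsection{Compactness}

From now on $W$ is a smooth projective variety of dimension $n$. Give the set of $\Zz$-valued valuations of $\Cc(W)/\Cc$ the topology of pointwise convergence. Having a center on a given affine model is an open and closed condition. So $v\mapsto v(D)$ is locally constant for every $\Rr$-Cartier divisor $D$ on a projective model. Put
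\[
\Val_C=\{v\in\Val\mid A_W(v)\le C\}.
\]

\begin{lemma}\label{lem:compact}
The space $\Val_C$ is compact. If $W$ is defined over a countable algebraically closed field $\kappa\subset\Cc$, then the elements of $\Val_C$ have only countably many restrictions to $\kappa(W)$.
\end{lemma}

\begin{proof}
Log canonical thresholds on $W$ are positive. So for each nonzero rational function $f$, the integers $v(f)$ are bounded on $\Val_C$. By Tychonoff's theorem the closure of $\Val_C$ is compact. Every $u$ in this closure is a $\Zz$-valued valuation satisfying
\begin{equation}\label{eq:closed}
u(K_{W'/W}+G)\le C
\end{equation}
for every higher smooth projective model $W'$ and every smooth, possibly empty, divisor $G$ on $W'$.

Suppose that the center of $u$ on $W'$ has codimension at least two. Blowing it up and resolving increases $u(K_{W'/W})$ by at least one. By \eqref{eq:closed} this process stops. So $u$ is divisorial, and \eqref{eq:closed} gives $A_W(u)\le C$.

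The same process, applied to models over $\kappa$, shows that $u|_{\kappa(W)}$ is an integral multiple of the order along a prime divisor on such a model. There are countably many of these.
\end{proof}

\subsection{Multiplicities of nef b-divisor classes}

\begin{proposition}\label{prop:siu}
If $\bP$ is a nef b-divisor class, then $\sigma_\bP$ is continuous on $\Val_C$.
\end{proposition}

\begin{proof}
We use the notation of Subsection \ref{subsec:b}. If $W''$ dominates $W'$, then $N_{W''}$ is at least the pullback of $N_{W'}$, since $\bP$ is nef. So $\sigma_\bP(v)=\sup_{W'}v(N_{W'})$, which is lower semicontinuous.

For upper semicontinuity, fix $c\in\Rr$, put $I=\{w\in\Val_C\mid\sigma_\bP(w)>c\}$, and let $u$ lie in the closure of $I$. We show that $\sigma_\bP(u)\ge c$.

Choose a very ample divisor $H$ such that $H-\bP_W$ is ample. Fix an integer $k\ge1$ and put $G=K_W+(k+n+1)H$. Consider the linear subspace
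\[
\Lambda=\{s\in H^0(W,G)\mid w(s)\ge kc-C\text{ for all }w\in I\}.
\]
By continuity, $u(s)\ge kc-C$ for all $s\in\Lambda$. Since $H^0(W,G)$ has finite dimension, $\Lambda$ is already cut out by a finite subset $I'\subset I$.

Take a model $g\colon W'\to W$ carrying the divisors that define $u$ and the elements of $I'$. Approximate $\bP_{W'}$ by $tL'$, with $t\in\Qq_{>0}$ and $L'$ mobile. Let $\mathfrak a$ be the base ideal of $g_*|L'|$. For a close enough approximation, $H-tg_*L'$ is ample and
\[
t\,w(\mathfrak a)>c\ \ (w\in I'),\qquad t\,u(\mathfrak a)<\sigma_\bP(u)+1/k.
\]

Let $\mathfrak b=\mathcal J(\mathfrak a^{kt})$ be the multiplier ideal. For every $v\in\Val$,
\[
kt\,v(\mathfrak a)-A_W(v)\le v(\mathfrak b)\le kt\,v(\mathfrak a).
\]
The first inequality follows from the definition of $\mathfrak b$. For the second, write $kt=m/m'$. Subadditivity gives $\mathfrak a^m\subset\mathcal J(\mathfrak a^m)\subset\mathfrak b^{m'}$ \cite[\S9.5]{Laz04}.

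By Nadel vanishing and Castelnuovo--Mumford regularity, $\Oo_W(G)\otimes\mathfrak b$ is globally generated \cite[\S9.4]{Laz04}. By the first inequality, applied to $w\in I'$, its sections lie in $\Lambda$. Therefore
\[
kc-C\le u(\mathfrak b)\le k\sigma_\bP(u)+1.
\]
Divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (1)$\Rightarrow$(2) is clear. So is (2)$\Rightarrow$(3), since every class on a smooth projective variety is a difference of ample classes.

Fix a log resolution $W$ of $(X_0,B_0+M_0)$. Choose $0<\epsilon\le1$ such that the coefficients of $B_W$ are at most $1-\epsilon$. Then $a_0\ge\epsilon A_W$, so
\[
U=\{v\in\Val\mid a_0(v)\le2n\}\subset\Val_C,\qquad C=2n/\epsilon.
\]
On $U$, both $A_W$ and the orders along the components of $B_W$ are integers between $0$ and $C$. Hence $a_0(U)$ is finite. If $q\ord_E\in U$, then $q\le C$. So (4) is equivalent to uniform convergence on $U$.

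Put $F_i=a_i-a_0$ and $F_\infty=\sup_iF_i$. The function $F_i$ is the order along $\bK_0-\bK_i$, which descends to a common resolution of $X_0$ and $X_i$. So the $F_i$ form an increasing sequence of continuous functions on $\Val_C$.

\medskip
(3)$\Rightarrow$(4). Numerically equivalent exceptional divisors are equal. Therefore
\[
F_\infty(v)=v(\bK_{0,W}-\bK_{\infty,W})+\sigma_\bP(v)-\sigma_\bQ(v).
\]
By Proposition \ref{prop:siu}, $F_\infty$ is continuous on $\Val_C$. By Lemma \ref{lem:compact} and Dini's theorem, $F_i\to F_\infty$ uniformly there.

\medskip
(4)$\Rightarrow$(1). Suppose that the MMP is infinite.

\emph{Step 1. Small log discrepancies accumulate on a countable set.} The $F_i$ converge uniformly on $U$, hence on its compact closure $\overline U$. So $F_\infty(\overline U)$ is compact.

The variety $W$, the common resolutions, and the prime components of all the divisors $\bK_0-\bK_i$ on them are defined over one countable algebraically closed field $\kappa$. Thus $F_\infty(v)$ depends only on $v|_{\kappa(W)}$. By Lemma \ref{lem:compact}, the compact set
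\[
\Sigma=a_0(U)+F_\infty(\overline U)
\]
is countable. If $a_i(w)\le2n$, then $w\in U$. So uniform convergence gives the following.
\begin{quote}
$(\dagger)$ If $i_l\to\infty$ and $a_{i_l}(w_l)\le2n$ for all $l$, then every accumulation point of the sequence $a_{i_l}(w_l)$ lies in $\Sigma$.
\end{quote}

\emph{Step 2. Denominators are bounded.} Take $N$, $r=(r_1,\dots,r_s)$, $a_{i,j}$ and $L_{i,j}$ from Lemma \ref{lem:decomp}. We claim that there is an integer $N'$ with $N'a_{i,j}(E)\in\Zz$ for all $i$, $j$ and $E$.

If not, there are indices $i_l$ and divisors $E_l$ such that the orders of the elements
\[
\theta_l=\bigl(Na_{i_l,j}(E_l)\bigr)_{j}\in(\Rr/\Zz)^s
\]
tend to infinity. For fixed $i$ these orders are bounded in terms of the Cartier indices of the $L_{i,j}$, so $i_l\to\infty$. We may assume that $\theta_l\ne0$, and then $E_l$ is exceptional over $X_{i_l}$.

After passing to a subsequence, the cyclic groups $\langle\theta_l\rangle$ converge in the Hausdorff metric to a closed subgroup $T$. By the pigeonhole principle they contain nonzero elements tending to $0$. The multiples of these elements show that $\dim T>0$. Hence $T$ contains the image of a line $\Rr\zeta$ with $\zeta\in\Zz^s\setminus\{0\}$.

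Fix $t\in\Rr$, and choose integers $k_l\ge1$ with $k_l\theta_l\to t\zeta$ in $(\Rr/\Zz)^s$. Apply Theorem \ref{thm:local} to $X_{i_l}$, $E_l$, $k_l$ and the divisors $L_{i_l,j}$. We get valuations $w_l$ with
\[
a_{i_l}(w_l)\le A_{X_{i_l}}(w_l)\le2n,\qquad \bigl(Na_{i_l,j}(w_l)\bigr)_j\equiv k_l\theta_l\pmod{\Zz^s}.
\]
These vectors are bounded, because $0\le a_{i_l,j}(w_l)\le2n/r_j$. A subsequence converges to $t\zeta+m$ for some $m\in\Zz^s$. By $(\dagger)$,
\[
t\langle r,\zeta\rangle\in N\Sigma+\langle r,\Zz^s\rangle.
\]
The set on the right is countable and $t$ is arbitrary, so $\langle r,\zeta\rangle=0$. This contradicts the linear independence of the $r_j$, and proves the claim.

\emph{Step 3. Each step makes definite progress.} By Step 2, all the functions $a_i$ take values in $\sum_j(r_j/N')\Zz_{\ge0}$. This set meets each bounded interval in finitely many points. So there is $\eta>0$ such that any two of its elements $a<a'$ with $a\le2n$ satisfy $a'-a\ge\eta$.

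For each $i$, pick a closed point in the exceptional locus of the $i$-th extremal contraction. Apply Theorem \ref{thm:local} to a divisor centered at this point. We get a valuation $w_i$ centered at the same point with $a_i(w_i)\le2n$. Then $w_i\in U$ and $a_{i+1}(w_i)>a_i(w_i)$. Hence
\[
a_{i+1}(w_i)-a_i(w_i)\ge\eta\quad\text{for all }i.
\]
This contradicts uniform convergence on $U$.
\end{proof}

\begin{remark}
The proof is unchanged if arbitrary small crepant maps between projective $\Qq$-factorial models are inserted between the steps. In that case (1) means that only finitely many flips and divisorial contractions occur.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Suppose that such a sequence exists. We verify condition (3) of Theorem \ref{thm:main}.

For b-divisor classes, write $\mathbf D\preceq\mathbf D'$ if $\mathbf D'-\mathbf D$ is pseudo-effective on every model. Pseudo-effective cones are closed and contain no lines. So $\preceq$ is a closed partial order, and its intervals are bounded on each model. If $D$ is nef on some projective model and $D_j$ is its pushforward to $X_j$, the negativity lemma gives
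\begin{equation}\label{eq:neg}
0\preceq\overline D\preceq\overline{D_j}.
\end{equation}
All limits below are taken on each model, along one non-principal ultrafilter on the given infinite set of indices.

(a) The classes $\bQ_i=\overline{H_i}$ and $\bP_i=\bK_i+\overline{H_i}$ come from nef divisors whose pushforwards to $X_0$ have bounded classes. By \eqref{eq:neg} they are bounded on every model, so they have nef limits $\bQ$ and $\bP$. On each model, the effective divisors $\bK_0-\bK_i$ have bounded classes, hence bounded coefficients. So $\bK_\infty$ has finite coefficients, and $\bK_\infty\equiv\bP-\bQ$.

(b) Put $\bP_i=\bK_i+\overline{H_i}$, and let $H_{i,j}$ be the birational transform of $H_i$ on $X_j$. Since $H_i$ is pseudo-effective, and by \eqref{eq:neg}, we have for every $j$
\[
\bK_i\preceq\bP_i\quad\text{and}\quad 0\preceq\bP_i\preceq\bK_j+\overline{H_{i,j}}.
\]
For fixed $j$ the classes $\overline{H_{i,j}}$ tend to $0$. So the $\bP_i$ have a nef limit $\bP$, and $0\preceq\bP\preceq\bK_j$ for all $j$. As in (a), it follows that $\bK_\infty$ has finite coefficients. Passing to the limit gives $\bK_\infty\preceq\bP\preceq\bK_\infty$. Hence $\bK_\infty\equiv\bP$.

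In both cases the sequence is finite by Theorem \ref{thm:main}, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mm}]
Suppose that an MMP with scaling of an ample divisor $H$ is infinite, and let $\lambda_i$ be its scaling numbers. If $\lim\lambda_i>0$, it is also an MMP with scaling for a klt pair with big boundary. This is impossible by \cite[Corollary 1.4.2]{BCHM10}; see \cite[Lemma 4.4]{BZ16}. So $\lambda_i\to0$.

After finitely many steps the MMP consists of flips. Let $H_i$ be $\lambda_i$ times the birational transform of $H$. Then $H_i$ is pseudo-effective, its class tends to $0$, and $K_{X_i}+B_i+M_i+H_i$ is nef. This contradicts Theorem \ref{thm:threshold}(b).
\end{proof}

\end{document}
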